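\documentclass[12pt]{amsart}

\usepackage{amsmath, amsfonts, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\divo}{div}
\DeclareMathOperator{\Divo}{Div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Corotational Maxwell fluid]{Global weak solutions for the corotational Maxwell fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the corotational Maxwell fluid, without solvent viscosity or any other regularization, in a bounded domain in 2D or 3D. We prove that all initial data of finite energy give rise to global weak solutions which obey the no-slip condition and the exact energy identity. For nonzero data there are infinitely many such solutions, even when a smooth one exists.
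\end{abstract}

\maketitle

\section{Introduction}

The Maxwell fluid is the simplest continuum that both flows and stores elastic energy. If frame indifference is ensured by the corotational derivative, its motion in a domain $\Omega\subset\R^n$, $n=2,3$, is governed by the problem
\begin{equation}\label{eq1}
\frac{\partial u}{\partial t}+\Divo(u\otimes u)+\nabla p=\Divo\sigma,
\end{equation}
\begin{equation}\label{eq2}
\sigma+\lambda\left(\frac{\partial\sigma}{\partial t}+u\cdot\nabla\sigma+\sigma W-W\sigma\right)=2\eta\cE,
\end{equation}
\begin{equation}\label{eq3}
\divo u=0,\qquad u\big|_{\partial\Omega}=0,
\end{equation}
\begin{equation}\label{eq4}
u|_{t=0}=a,\qquad \sigma|_{t=0}=\sigma_0 .
\end{equation}
The unknowns are the velocity $u$, the pressure $p$ and the deviatoric (symmetric and traceless) stress $\sigma$. The tensors $\cE=\cE(u)$ and $W=W(u)$ are the symmetric and the skew parts of $\nabla u=(\partial u_i/\partial x_j)$. The relaxation time $\lambda$ and the viscosity $\eta$ are positive constants, and we put $\mu=\eta/\lambda$. With $\|\cdot\|$ denoting the $L_2$-norm, smooth solutions satisfy
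\begin{equation}\label{en}
\E(u,\sigma)(t)+\frac1\eta\int_0^t\|\sigma(s)\|^2ds=\E(a,\sigma_0),\qquad
\E(u,\sigma)=\|u\|^2+\frac{\|\sigma\|^2}{2\mu}.
\end{equation}

This identity controls no derivative, so it does not even give a meaning to the product $\sigma W$. Besides, the system changes type at large stresses \cite{jrs}, and smooth solutions cannot be expected to persist \cite{ren}. Global results for large data have therefore dealt with modified equations. Lions and Masmoudi \cite{lm} obtained weak solutions in the presence of a Newtonian solvent. Vorotnikov \cite{vor} replaced \eqref{eq1} by its Lagrangian averaged ($\alpha$-) version and constructed dissipative solutions in the sense of Lions \cite{lions}. He pointed out that no global solvability theorem was available for \eqref{eq1}--\eqref{eq4} itself, even in the plane, and that his method does not apply to it. To our knowledge, this problem has remained open.

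We solve it here, in both dimensions and for all data of finite energy. Our solutions are continuous in the energy space, satisfy \eqref{en} at every moment, and satisfy \eqref{eq2} in the sense of distributions, with $\nabla u$ and $\sigma W$ being integrable functions away from $t=0$. We also find that every nonzero datum has infinitely many such solutions. Hence weak--strong uniqueness, which is the defining feature of dissipative solutions for the Euler and Maxwell-$\alpha$ equations \cite{lions,vor}, fails for the corotational Maxwell fluid.

The proof is a convex integration argument in the tradition of De Lellis and Sz\'ekelyhidi \cite{dls}. This method has given global weak solutions of the Euler equations \cite{wied,sw}, and non-uniqueness for the Navier--Stokes \cite{bv}, power-law \cite{bms}, Euler-$\alpha$ \cite{bn} and hyper-viscous compressible Oldroyd-type \cite{lqzz} equations. We alternate two operations.

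The first one is specific to \eqref{eq2} and is the main new ingredient. A simple shear, however strong, only rotates the corotational stress about a fixed tensor. One can thus strain the bulk of the fluid at will and undo the displacement in thin slip bands, where the stress stays bounded. This removes any error from \eqref{eq2} and leaves an arbitrarily small error in \eqref{eq1}. It also allows us to release elastic energy faster than relaxation does.

The second operation removes the error from \eqref{eq1} by means of one small, fast vortex dipole. This idea is due to Bru\`e, Colombo and Kumar \cite{bck}; temporal correctors of the kind we use appear in \cite{bv,cl}. In 2D the dipole disturbs the stress by more than the error it corrects, so it cannot be iterated alone. The slip bands repair this disturbance.

Section 2 fixes the notation and states the main result (Theorem \ref{mai}). The two operations are described in Section 3 and iterated in Section 4. In Section 5 we construct the starting point of the iteration, prove the theorem and list some open problems. The appendix recalls the classical dipoles.

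\section{Preliminaries, notation and the main result}

Throughout, $\Omega$ is a bounded domain; no regularity of its boundary is needed. Let $\cV$ be the set of smooth divergence-free fields with compact support in $\Omega$, and let $H$ and $V$ be its closures in $L_2$ and $H^1$. By $\R^{n\times n}_0$ we denote the symmetric traceless matrices. We write $(\cdot,\cdot)$ for the integral over $\Omega$ of the Euclidean scalar product, $(\Divo R)_i=\sum_j\partial R_{ij}/\partial x_j$, and $[A,B]=AB-BA$. The letter $C$ denotes constants which may depend on $\Omega$, $\lambda$, $\eta$ and $\E_0=\E(a,\sigma_0)$.

Errors in \eqref{eq1} will be measured in the space $X$ of linear functionals on $\cV$ of the form $\Divo R:\varphi\mapsto-(R,\nabla\varphi)$, where $R\in L_1$ is symmetric. It is a Banach space with the quotient norm
$$\|f\|_*=\inf\{\|R\|_{L_1}:\ f=\Divo R\ \text{ on }\cV\}.$$
Gradients vanish in $X$.

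\begin{lemma}\label{lx}
a) Every finite vector measure on $\overline\Omega$ belongs to $X$, and its norm in $X$ is at most $C$ times its total variation. A bounded sequence of such measures which converges weakly also converges in $X$.

b) The set $\cV$ is dense in $X$.
\end{lemma}

\begin{proof}
Let $N$ be the fundamental solution of the Laplacian in $\R^n$. A measure $\omega$ coincides in $X$ with $2\Divo\cE(N*\omega)$. The map $y\mapsto\nabla N(\cdot-y)$ is continuous from the compact set $\overline\Omega$ to $L_1(\Omega)$, and a) follows. The elements $\Divo R$ with $R\in C_0^\infty$ are dense in $X$. Each of them coincides in $X$ with its orthogonal projection onto $H$, which is an $L_2$-limit of elements of $\cV$. This gives b).
\end{proof}

\begin{defn}\label{def}
Let $a\in H$, $\sigma_0\in L_2(\Omega,\R^{n\times n}_0)$. A \emph{weak solution} to \eqref{eq1}--\eqref{eq4} is a pair
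$$u\in C([0,\infty);H),\qquad \sigma\in C([0,\infty);L_2(\Omega,\R^{n\times n}_0))$$
which satisfies \eqref{eq4}, has the properties
$$u\in L_{1,loc}((0,\infty);W^{1,1}_0(\Omega)),\qquad |\sigma||\nabla u|\in L_{1,loc}((0,\infty);L_1(\Omega)),$$
and obeys
\begin{equation}\label{w1}
\frac d{dt}(u,\varphi)=(u\otimes u-\sigma,\nabla\varphi),
\end{equation}
\begin{equation}\label{w2}
\frac d{dt}(\sigma,\Phi)-\sum_{i=1}^n\Big(u_i\sigma,\frac{\partial\Phi}{\partial x_i}\Big)+\Big([\sigma,W]+\frac\sigma\lambda-2\mu\cE,\Phi\Big)=0
\end{equation}
in the sense of distributions on $(0,\infty)$, for all $\varphi\in\cV$ and all matrix fields $\Phi\in C^1(\R^n)$.
\end{defn}

\begin{theorem}\label{mai}
Let $\Omega\subset\R^n$, $n=2,3$, be a bounded domain.

a) For any $a\in H$ and $\sigma_0\in L_2(\Omega,\R^{n\times n}_0)$ there is a weak solution to \eqref{eq1}--\eqref{eq4} which satisfies the energy identity \eqref{en} for all $t\ge0$. If $(a,\sigma_0)\neq(0,0)$, there are infinitely many such solutions.

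b) If $a\in V$ and $\sigma_0\ne0$, then infinitely many of these solutions also satisfy $(1+|\sigma|)|\nabla u|\in L_1(\Omega\times(0,T))$ for every $T>0$.
\end{theorem}

For example, let $0\neq\phi\in C_0^\infty(\Omega)$ and $\sigma_0=\nabla^2\phi-\frac1n\Delta\phi\,I$. Then $\Divo\sigma_0$ is a gradient, so $u=0$, $\sigma=e^{-t/\lambda}\sigma_0$ is a global smooth solution, as small as we please. By b), it is not the only solution with these data and with the energy identity. Consequently, no notion of dissipative solution for \eqref{eq1}--\eqref{eq4} can contain all weak solutions satisfying \eqref{en} and at the same time enjoy weak--strong uniqueness.

\section{Slip bands and vortex dipoles}

Let $J$ be a compact time interval. We say that a pair $(u,\sigma)$ is \emph{smooth on} $J$ if it is of class $C^\infty$ on $\Omega\times J$, vanishes for $x$ outside a compact subset of $\Omega$, $\divo u=0$, and $\sigma$ takes values in $\R^{n\times n}_0$. Its residuals are
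$$f[u,\sigma]=\partial_tu+\Divo(u\otimes u-\sigma)\in X,$$
$$g[u,\sigma]=D_t\sigma+[\sigma,W(u)]+\frac\sigma\lambda-2\mu\cE(u)\in\R^{n\times n}_0,$$
where $D_t=\partial_t+u\cdot\nabla$. We also use the weight $m=1+|\sigma|$. Quantities related to a pair $(\tilde u,\tilde\sigma)$ carry a tilde.

\begin{lemma}\label{slip}
Let $(u,\sigma)$ be smooth on $J$, and let $\eps>0$. There is a pair $(\tilde u,\tilde\sigma)$, smooth on $J$ and equal to $(u,\sigma)$ near the ends of $J$, such that
\begin{equation}\label{s1}
\sup_J\big(\|\tilde u-u\|+\|\tilde\sigma-\sigma\|+\|\tilde f-f\|_*\big)\le\eps,\qquad|\tilde\sigma|\le|\sigma|+C,
\end{equation}
\begin{equation}\label{s2}
\int_J\|\tilde g\|_{L_1}\le\eps,\qquad
\int_J\|m\nabla(\tilde u-u)\|_{L_1}\le C\int_J\|mg\|_{L_1}+\eps .
\end{equation}
\end{lemma}

\begin{proof}
For orthonormal vectors $\xi,\nu$, put
$$A=\tfrac12(\xi\otimes\nu-\nu\otimes\xi),\qquad \sigma_*=\mu(\xi\otimes\xi-\nu\otimes\nu),$$
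$$L_{\xi,\nu}(\sigma)=\mu(\xi\otimes\nu+\nu\otimes\xi)+[A,\sigma].$$
Adding $\xi\otimes\nu$ to $\nabla u$ changes $g$ by $-L_{\xi,\nu}(\sigma)$. Since $A\xi=-\nu/2$ and $A\nu=\xi/2$, we have the key identity
\begin{equation}\label{key}
L_{\xi,\nu}(\sigma)=[A,\sigma-\sigma_*].
\end{equation}

\emph{Step 1.} Fix orthonormal $\xi^0,\nu^0$, a function $\beta\in C_0^\infty(\Omega\times\operatorname{int}J)$ and a bounded continuous weight $m\geq0$. We construct a pair which satisfies \eqref{s1} with $C=3\mu$, and
\begin{equation}\label{s3}
\begin{gathered}
\int_J\|\tilde g-g+\beta L_{\xi^0,\nu^0}(\sigma)\|_{L_1}\le\eps,\\
\int_J\|m\nabla(\tilde u-u)\|_{L_1}\le2\int_J\|m\beta\|_{L_1}+\eps .
\end{gathered}
\end{equation}

Split $J$ into short intervals $[t_i,t_{i+1}]$. On each of them let $\psi$ solve $D_t\psi=0$, $\psi(t_i,x)=\nu^0\cdot x$. Put $\nu=\nabla\psi/|\nabla\psi|$, and let $\xi$ be the normalized projection of $\xi^0$ onto $\nu^\perp$. If the intervals are short enough, $(\xi,\nu)$ is uniformly close to $(\xi^0,\nu^0)$, so it suffices to get \eqref{s3} with $L=L_{\xi,\nu}$. Changing $\beta$ slightly in $L_1$, we may assume that it vanishes near all the moments $t_i$. We now work on one interval.

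Let $D_t\gamma=\beta$, $\gamma(t_i)=0$; the function $\gamma$ has compact support in $x$. Take a smooth $\chi(t)\in[0,1]$ which equals $1$ on $\supp\beta$ and vanishes near $t_{i+1}$. Let $k\ge0$ be a smooth $1$-periodic function with mean value $1$, supported on an interval of length $\delta$ in each period, and let $K$ be a periodic function with $K''=1-k$. For large $\kappa$, set
$$\tilde u=u+w,\qquad w=\Divo\left(\frac{2\beta K(\kappa\psi)}{\kappa^2|\nabla\psi|^2}A\right).$$
The field $w$ is divergence-free because $A$ is skew. For fixed $\delta$,
\begin{equation}\label{s4}
\begin{gathered}
w=O(\kappa^{-1}),\qquad w\cdot\nabla\psi=O(\kappa^{-2}),\\
\nabla w=\beta\,(1-k(\kappa\psi))\,\xi\otimes\nu+O(\kappa^{-1}).
\end{gathered}
\end{equation}
Thus the additional shear rate is $\beta$ outside the bands $Z=\{\kappa\psi\in\supp k\}$. Inside them we let the stress rotate:
$$\tilde\sigma=(1-\chi)\sigma+\chi\big(\sigma_*+Q(\sigma-\sigma_*)Q^\top\big),\quad Q=e^{\vartheta A},\quad\vartheta=-k(\kappa\psi)\gamma .$$
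Then $\tilde\sigma$ is symmetric and traceless, and $|\tilde\sigma|\le|\sigma|+2|\sigma_*|\le|\sigma|+3\mu$. It equals $\sigma$ outside $Z\cap\supp\gamma$ and near the ends of the interval.

We have $D_t\vartheta=-k\beta$ and
$$Q=I+2\sin(\vartheta/2)A+4(1-\cos(\vartheta/2))A^2.$$
Hence $D_tQ+k\beta AQ$ is bounded independently of $\delta$ and $\kappa$. By \eqref{key}, and since $\chi=1$ wherever $\beta\neq0$,
$$D_t\tilde\sigma=D_t\sigma-k\beta L(\tilde\sigma)+O(1)\mathbf 1_Z ,$$
where $O(1)$ is independent of $\delta$ and $\kappa$. For fixed $\delta$, \eqref{s4} yields $w\cdot\nabla\tilde\sigma=O(\kappa^{-1})$. Therefore
\begin{align*}
\tilde g&=g-k\beta L(\tilde\sigma)-(1-k)\beta L(\tilde\sigma)+O(1)\mathbf 1_Z+O(\kappa^{-1})\\
&=g-\beta L(\sigma)+O(1)\mathbf 1_Z+O(\kappa^{-1}).
\end{align*}
The flow of $u$ preserves volume and makes $\psi$ a linear function of the Lagrangian variable. So, as $\kappa\to\infty$, the measure of each time slice of $Z$ tends to $\delta|\Omega|$, and $\iint m|\nabla w|$ tends to $\int_0^1|1-k|\cdot\iint m|\beta|\le2\iint m|\beta|$. Moreover, $\partial_tw$ is bounded and tends weakly to zero, uniformly in $t$, so $\|\partial_tw\|_*\to0$ uniformly by Lemma \ref{lx}. Choosing first $\delta$ small and then $\kappa$ large, we obtain \eqref{s1} and \eqref{s3}.

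\emph{Step 2.} Choose a basis of $\R^{n\times n}_0$ of the form $\xi_j\otimes\nu_j+\nu_j\otimes\xi_j$ with orthonormal $\xi_j,\nu_j$. For any $\sigma$,
$$L_{\xi_j,\nu_j}(\sigma)+L_{\nu_j,\xi_j}(\sigma)=2\mu(\xi_j\otimes\nu_j+\nu_j\otimes\xi_j).$$
So $g$ is arbitrarily close in $L_1(\Omega\times J)$ to a sum
$$\sum_j\beta_j\big(L_{\xi_j,\nu_j}(\sigma)+L_{\nu_j,\xi_j}(\sigma)\big)$$
with $\beta_j\in C_0^\infty$ and $\sum_j\iint m|\beta_j|\le C\iint m|g|$. Apply Step 1 to the at most ten terms of this sum, one after another, keeping the original weight $m$. Each application changes the stress, and hence the remaining terms, arbitrarily little in $L_1$. This proves the lemma.
\end{proof}

\begin{lemma}\label{dip}
There is $C_0=C_0(n)$ with the following property. Let $(u,\sigma)$ be smooth on $J$, let $\|f\|_*<e$ on $J$, and let $\eps>0$. Then there is a field $w$, continuous in $t$ and vanishing at the ends of $J$, such that $(u+w,\sigma)$ is smooth on each interval of a finite partition of $J$ and, for all $t\in J$,
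\begin{equation}\label{d1}
\|w\|^2+\|\nabla w\|_{L_1}^2\le C_0e,\qquad\|w\|_{L_1}+\|f[u+w,\sigma]\|_*\le\eps .
\end{equation}
\end{lemma}

\begin{proof}
In this proof $C$ depends only on $n$. After subdividing $J$, we may assume that $f$ is as close as we wish to a constant element $-\Divo R$, where $R\in C_0^\infty$ is symmetric and $\|R\|_{L_1}<e$. The terms $u\otimes w$ and $w\otimes u$ are controlled by $\|w\|_{L_1}$. It therefore suffices to make $\partial_tw+\Divo(w\otimes w)$ uniformly close to $\Divo R$ in $X$.

\emph{Step 1: segments.} Fix $0\le\phi\in C_0^\infty(0,1)$ with $\int\phi=1$. For a point $x_0$, a unit vector $\xi$ and $\ell>0$, put
$$y(s)=x_0+\ell\xi\int_0^s\phi,\qquad F_{x_0,\xi}(s)=\ell^{-1}\phi'(s)\,\xi\,\delta_{y(s)},\qquad0\le s\le1 .$$
Integration by parts gives
\begin{equation}\label{d2}
\int_0^1F_{x_0,\xi}\,ds=\Divo\left(\xi\otimes\xi\int_0^1\phi^2\delta_{y(s)}\,ds\right).
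\end{equation}
Take a finite union of orthonormal bases $\{\xi_k\}$ for which the matrices $\xi_k\otimes\xi_k$ span the symmetric ones. Adding to $R$ a scalar function times $I$, which does not change $\Divo R$ in $X$, we can write $R=\sum\gamma_k\,\xi_k\otimes\xi_k$ with $0\le\gamma_k\in C_0^\infty(\Omega)$ and $\sum\int\gamma_k\le Ce$.

Integrate \eqref{d2} with $\xi=\xi_k$ against $\gamma_k(x_0)\,dx_0/\int\phi^2$ and sum over $k$. As $\ell\to0$, the result converges uniformly to $\Divo R$. Fix a small $\ell$ and replace the integrals by Riemann sums. The left-hand side of \eqref{d2} is a finite measure, so Lemma \ref{lx} shows that $\Divo R$ is as close as we wish in $X$ to a finite sum
\begin{equation}\label{d3}
\bar F=\sum_jc_j\int_0^1F_{x_j,\xi_j}\,ds,\qquad c_j>0,\quad\sum_jc_j\le Ce,
\end{equation}
whose segments lie in $\Omega$. If the sum is empty, we take $w=0$. Otherwise put $e_1=\sum c_j/(2\pi)$.

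\emph{Step 2: one flight.} Consider one of the segments, and let $U$ be the dipole from Lemma \ref{ldip} with the direction $\xi$ and a small $\delta$. Let $d>0$ be less than the distance from the segment to $\partial\Omega$. Cutting off the skew potential of $U_\infty$ near the origin, we find a smooth divergence-free field $Y$ on $\R^n$ equal to $-U_\infty$ for $|x|\ge d$. Given a small duration $\tau'$, define $b=\ell/\tau'$, define $r$ by $b^2r^n=e_1$, and set
$$w=b\,\phi(s)\,U\Big(\frac{x-y(s)}r\Big)+\frac{e_1\tau'}{\ell}\phi(s)\,Y(x-y(s)),\qquad s=t/\tau'\in[0,1].$$
Since $br^n=e_1\tau'/\ell$ and $U_\infty$ is homogeneous of degree $-n$, the two terms cancel for $|x-y(s)|\ge d$ once $2r\le d$. Thus $w(t)\in\cV$. As $\tau'\to0$, we have $r\to0$ and, uniformly in $s$,
\begin{equation}\label{d4}
\begin{gathered}
\|w\|^2\le Ce_1+o(1),\qquad\|w\|_{L_1}\to0,\\
\|\nabla w\|_{L_1}\le C\sqrt{e_1}\,r^{n/2-1}+o(1).
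\end{gathered}
\end{equation}

The centre $y$ moves with the velocity $b\phi\xi$, which is the proper velocity of the dipole $b\phi U$. By Lemma \ref{ldip}\,b), the first term of $w$ contributes
$$\frac b{\tau'}\phi'\,U\Big(\frac{x-y}r\Big)=\frac{e_1}\ell\phi'\,r^{-n}U\Big(\frac{x-y}r\Big)$$
to $\partial_tw+\Divo(w\otimes w)$, up to an element of $X$ of norm at most $Ce_1\delta$. By Lemmas \ref{ldip}\,c) and \ref{lx}, this contribution converges in $X$ to $2\pi e_1F_{x_0,\xi}(s)$, uniformly in $s$. The quadratic terms that contain $Y$ tend to zero in $L_1$. Hence
\begin{equation}\label{d5}
\partial_tw+\Divo(w\otimes w)=2\pi e_1F_{x_0,\xi}(s)+\frac{e_1}\ell\frac d{ds}\big(\phi\,Y(\cdot-y)\big)
\end{equation}
up to an error of norm $Ce_1\delta+o(1)$ in $X$. The last term of \eqref{d5} has zero integral over $s\in[0,1]$.

\emph{Step 3: averaging in time.} Let $J$ begin at $t=0$, and split it into periods of length $\tau$. In each period perform the flights one after another, the $j$-th one during the time $\tau'=\tau c_j/(2\pi e_1)$. By \eqref{d5}, the resulting field satisfies
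$$\|\partial_tw+\Divo(w\otimes w)-F(t/\tau)\|_*\le Ce_1\delta+o(1),\qquad\tau\to0 .$$
Here $F$ is a continuous $1$-periodic function with values in $X$. It does not depend on $\tau$, and its mean value is the element $\bar F$ from \eqref{d3}.

By Fej\'er's theorem and Lemma \ref{lx}\,b), $F-\bar F$ can be approximated uniformly in $X$ by a trigonometric polynomial $h$ with zero mean and with coefficients in $\cV$. Add to $w$ the corrector $-\tau\int_0^{t/\tau}h(s)\,ds$. It vanishes at the ends of $J$, its $C^1$-norm in $x$ is $O(\tau)$, and its time derivative is $-h(t/\tau)$. For small $\tau$, the new field $w$ has $\partial_tw+\Divo(w\otimes w)$ uniformly close to $\bar F$, and \eqref{d4} gives the other bounds in \eqref{d1}.
\end{proof}

\section{The iteration and passage to the limit}

We call a pair $(u,\sigma)$ on $\Omega\times(0,\infty)$ \emph{regular} if it is continuous and is smooth on each interval of some locally finite partition of $(0,\infty)$. At the points of the partition, conditions on the residuals refer to both one-sided values. If a regular pair tends to $(a,\sigma_0)$ in $L_2$ as $t\to0$, we define its \emph{energy gap}
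$$\Gamma(t)=\E_0-\E(u,\sigma)(t)-\frac1\eta\int_0^t\|\sigma(s)\|^2ds .$$
Note that $\Gamma\le\E_0$ and $\Gamma(t)\to0$ as $t\to0$. Put $C_*=4C_0$ and $M(t)=1+\|\sigma(t)\|_{L_\infty}$. A \emph{dyadic interval} is an interval $[2^k,2^{k+1}]$, $k\in\mathbb Z$.

\begin{defn}
A \emph{subsolution} is a regular pair which tends to $(a,\sigma_0)$ in $L_2$ as $t\to0$ and satisfies
\begin{equation}\label{sub}
\inf_{t\ge s}\big(\Gamma(t)-C_*\|f(t)\|_*\big)>0\qquad\text{for every }s>0 .
\end{equation}
\end{defn}

We stress that a subsolution need not satisfy \eqref{eq2} even approximately.

\begin{lemma}\label{step}
Let $(u,\sigma)$ be a subsolution, and let $\eps(t)$ be a positive continuous function on $(0,\infty)$. There is a subsolution $(\tilde u,\tilde\sigma)$ such that
\begin{equation}\label{i1}
\tilde\Gamma\le\Gamma/4,\quad\|\tilde u-u\|^2\le C\Gamma,\quad\|\tilde\sigma-\sigma\|\le\eps,\quad|\tilde\sigma|\le|\sigma|+C,
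\end{equation}
and, for every dyadic interval $J$,
\begin{equation}\label{i2}
\begin{gathered}
\int_J\|\tilde m\tilde g\|_{L_1}\le\int_J\eps,\\
\int_J\|m\nabla(\tilde u-u)\|_{L_1}\le C\int_J\big(\|mg\|_{L_1}+M^2\sqrt\Gamma+\eps\big).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\eps\le\Gamma$. Let us call a quantity \emph{negligible} if it can be made smaller than any prescribed positive continuous function of $t$.

Refine the partition so that it contains the points $2^k$ and, on each of its intervals, $\|f\|_*<e<\Gamma/C_*$ for some constant $e$. Applying Lemma \ref{dip} on each interval, we get a field $w$ with
$$\|w\|^2+\|\nabla w\|_{L_1}^2\le\Gamma/4$$
for which $\|w\|_{L_1}$ and $\|f[u+w,\sigma]\|_*$ are negligible. In particular, $(u,w)$ is negligible, and the gap $\Gamma_1$ of the pair $(u+w,\sigma)$ lies between $\Gamma/2$ and $2\Gamma$.

Next we fill most of this gap. Let $Z$ be a smooth, compactly supported steady solution of the Euler equations in $\R^n$ with unit $L_2$-norm. For $n=2$ a circular flow will do, and for $n=3$ such a solution was constructed by Gavrilov \cite{gav}. Choose a smooth function $\rho(t)>0$ with $|\Gamma_1-\rho-\Gamma/8|\le\Gamma/100$, and functions $\chi_k\in C_0^\infty(2^{k-1},2^{k+1})$ with $\sum\chi_k^2=1$. Let the points $x_k\in\Omega$ alternate between two positions, and put
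$$z=\sqrt{\rho(t)}\sum_k\chi_k(t)\,r_k^{-n/2}Z\Big(\frac{x-x_k}{r_k}\Big).$$
For small $r_k$, consecutive terms have disjoint supports. Thus $\|z\|^2=\rho$, $\|\nabla z\|_{L_1}\le C\sqrt\rho$, and $\Divo(z\otimes z)$ is a gradient. Moreover, $\|z\|_{L_1}$ and $\|\partial_tz\|_{L_1}$ are negligible. So, with $v=w+z$, the pair $(u+v,\sigma)$ has a negligible residual $f$, and its gap differs from $\Gamma/8$ by at most $\Gamma/50$. Its second residual is
$$g_2=g+v\cdot\nabla\sigma+[\sigma,W(v)]-2\mu\cE(v).$$
Since $\|v\|_{L_1}$ is negligible, we may arrange that
$$\|mg_2\|_{L_1}\le\|mg\|_{L_1}+CM^2\sqrt\Gamma+\eps .$$

Finally, enumerate the intervals $J_1,J_2,\dots$ of the partition for $(u+v,\sigma)$, and apply Lemma \ref{slip} on each of them with a sufficiently small tolerance. We require, in particular, that $\frac1\eta\int_{J_j}\|\sigma\|^2$ change by at most
$$2^{-j}\inf\{\Gamma(t):t\ge\min J_j\}/100,$$
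which is positive by \eqref{sub}. The resulting pair has $\Gamma/16\le\tilde\Gamma\le\Gamma/4$ and $C_*\|\tilde f\|_*\le\Gamma/32$. The remaining assertions in \eqref{i1} and \eqref{i2} follow from \eqref{s1}, \eqref{s2} and the bounds for $v$ and $g_2$. By \eqref{i1}, the new pair has the same limit at $t=0$, so it is a subsolution.
\end{proof}

\begin{prop}\label{lim}
Let $(u_0,\varsigma_0)$ be a subsolution, with the associated quantities $g_0,m_0,M_0$, and let $\eps(t)$ be positive and continuous on $(0,\infty)$. There is a weak solution $(u,\sigma)$ to \eqref{eq1}--\eqref{eq4} satisfying \eqref{en} and $\|\sigma-\varsigma_0\|\le\eps$. For every dyadic interval $J$,
\begin{equation}\label{cost}
\int_J\big\|(1+|\sigma|)\nabla u\big\|_{L_1}\le C\int_J\big(\|m_0\nabla u_0\|_{L_1}+\|m_0g_0\|_{L_1}+M_0^2\big).
\end{equation}
\end{prop}

\begin{proof}
Construct subsolutions $(u_q,\varsigma_q)$, $q\geq1$, by applying Lemma \ref{step} to $(u_q,\varsigma_q)$ with
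$$\eps_q=\frac{2^{-q-1}\min\{\eps,t,1\}}{1+\|\nabla u_q\|}.$$
Then $\Gamma_q\le4^{-q}\Gamma_0$ and $M_q\le M_0+Cq$. By \eqref{i1}, the sequence converges in $L_2$, uniformly in $t$. Its limit $(u,\sigma)$ is continuous on $[0,\infty)$ and satisfies \eqref{eq4} and $\|\sigma-\varsigma_0\|\le\eps$. Since $\Gamma_q\to0$, it satisfies \eqref{en}.

Summing \eqref{i2} over $q$, we get
$$\sum_q\int_J\|m_q\nabla(u_{q+1}-u_q)\|_{L_1}\le C\int_J\big(\|m_0g_0\|_{L_1}+M_0^2\big).$$
Thus $u_q\to u$ in $L_1(J;W^{1,1}_0)$. Furthermore, $|\varsigma_{q+1}|\le Cm_q$, whence
$$\|\varsigma_{q+1}\otimes\nabla u_{q+1}-\varsigma_q\otimes\nabla u_q\|_{L_1}\le C\|m_q\nabla(u_{q+1}-u_q)\|_{L_1}+\eps_q\|\nabla u_q\| .$$
So the products $\varsigma_q\otimes\nabla u_q$ converge in $L_1(\Omega\times J)$, necessarily to $\sigma\otimes\nabla u$, and \eqref{cost} holds. Finally, $\|f_q\|_*\le\Gamma_q/C_*\to0$ uniformly, and $g_q\to0$ in $L_1(\Omega\times J)$. Every term of \eqref{w1} and \eqref{w2} now passes to the limit.
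\end{proof}

\section{Subsolutions and proof of the main result}

Since the stress of a subsolution is unconstrained, we may let it relax twice as fast as \eqref{eq2} prescribes. This opens an energy gap at $t=0$. The use of a viscous approximation to build a subsolution goes back to \cite{sw}.

\begin{lemma}\label{ex1}
Let $a\in H$, $\sigma_0\in L_2(\Omega,\R^{n\times n}_0)$ and $\E_0>0$. Then a subsolution exists.
\end{lemma}

\begin{proof}
Put $\omega(t)=(t/(1+t))^3$ and $\eps(t)=\eps_0\omega(t)$, where $\eps_0\in(0,1)$ will be chosen at the end. The constants $c,C>0$ below do not depend on $\eps_0$.

\emph{Step 1: an auxiliary problem.} Let $\{\varphi_j\}\subset\cV$ be an orthonormal basis of $H$ whose span is $C^1$-dense in $\cV$. We look for $u_N$ in the span of $\varphi_1,\dots,\varphi_N$ and $\sigma_N\in L_2(\Omega,\R^{n\times n}_0)$ such that
$$\frac d{dt}(u_N,\varphi_j)=(u_N\otimes u_N-\sigma_N-S_N,\nabla\varphi_j),\qquad j\le N,$$
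$$\partial_t\sigma_N+\frac2\lambda\sigma_N=2\mu\cE(u_N),\qquad S_N=\frac{\eps(t)\,\cE(u_N)}{1+\|\cE(u_N)\|}.$$
The initial values are the projection of $a$, and $\sigma_0$. This ordinary differential equation has a global solution, because
$$\frac d{dt}\E(u_N,\sigma_N)+\frac2\eta\|\sigma_N\|^2+2\eps\frac{\|\cE(u_N)\|^2}{1+\|\cE(u_N)\|}=0 .$$
By this identity and Korn's equality, $u_N$ is bounded in $L_\infty(0,\infty;H)$ and in $L_{1,loc}((0,\infty);V)$. The functions $(u_N,\varphi_j)$ and $(\sigma_N,\Phi)$, where $\Phi$ is smooth on $\R^n$, are Lipschitz uniformly in $N$. Along a subsequence, $(u_N,\sigma_N)(t)$ therefore converges weakly in $L_2$, for every $t$, to a weakly continuous pair $(u,\sigma)(t)$. As $V\subset H$ is compact, $u_N\to u$ in $L_{1,loc}((0,\infty);H)$, and hence in $L_2(0,T;H)$ for all $T$. In the limit,
\begin{equation}\label{a1}
\partial_tu+\Divo(u\otimes u-\sigma-S)=0\ \text{ in }X,\qquad\|S(t)\|\le\eps(t),
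\end{equation}
\begin{equation}\label{a2}
\frac d{dt}(\sigma,\Phi)+\frac2\lambda(\sigma,\Phi)=-2\mu(u,\Divo\Phi),
\end{equation}
\begin{equation}\label{a3}
\E(u,\sigma)(t)+\frac2\eta\int_0^t\|\sigma\|^2\le\E_0,\qquad t\ge0 .
\end{equation}
Here $\Phi$ is any smooth field on $\R^n$ with values in $\R^{n\times n}_0$. By \eqref{a3} and weak continuity, $(u,\sigma)(t)\to(a,\sigma_0)$ in $L_2$ as $t\to0$.

We claim that
\begin{equation}\label{a4}
\frac1\eta\int_0^t\|\sigma\|^2\ge c\,\omega(t).
\end{equation}
If $\sigma_0\ne0$, choose $\Phi$ with $(\sigma_0,\Phi)=1$; then $(\sigma(t),\Phi)=1+O(t)$ by \eqref{a2}. If $\sigma_0=0$, choose $\varphi\in\cV$ with $(a,\varphi)=1$, and let $\Phi$ be twice the symmetric gradient of the Newtonian potential of $\varphi$. Then $\tr\Phi=0$ and $\Divo\Phi=\varphi$. By \eqref{a1}, $(u(t),\varphi)=1+O(t)$, and \eqref{a2} gives $(\sigma(t),\Phi)=-2\mu t+O(t^2)$. In both cases the remainders are uniform in $\eps_0$, and \eqref{a4} follows.

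\emph{Step 2: smoothing.} Let $d(t)=\eps_0(t/(1+t))^4$, so that $d\le\min\{t,\eps\}$ and $0\le d'\le4\eps$. Fix a probability density $\rho\in C_0^\infty(0,1)$ and write
$$\bar v(t)=\int_0^1v(t+s\,d(t))\rho(s)\,ds .$$
The functions $\bar u,\bar\sigma$ are smooth in $t>0$ with values in $L_2$. The tensor $R=\overline{u\otimes u}-\bar u\otimes\bar u$ is positive semidefinite, continuous in $t$ with values in $L_1$, and tends to zero as $t\to0$. From \eqref{a1} we get
\begin{equation}\label{a5}
\|\partial_t\bar u+\Divo(\bar u\otimes\bar u+R-\bar\sigma)\|_*\le C\eps .
\end{equation}
By Jensen's inequality and $d'\geq0$, we have $\int_0^t\|\bar\sigma\|^2\le\int_0^{t+d(t)}\|\sigma\|^2$. Together with \eqref{a3} and \eqref{a4}, this yields
\begin{equation}\label{a6}
\E_0-\E(\bar u,\bar\sigma)-\int_\Omega\tr R-\frac1\eta\int_0^t\|\bar\sigma\|^2\ge c\,\omega-C\eps .
\end{equation}

Interpolate $\bar u$ and $\bar\sigma$ linearly on a fine, locally finite grid in $(0,\infty)$, and approximate the nodal values by elements of $\cV$ and of $C_0^\infty(\Omega,\R^{n\times n}_0)$. This gives a regular pair which approximates $\bar u$, $\partial_t\bar u$ and $\bar\sigma$ in $L_2$ within $\eps(t)/(1+t^2)$. Using simple functions, the spectral theorem and a partition of unity $\sum\chi_i^2(t)=1$, we approximate $R$ in $L_1$, within $\eps(t)$, by a sum
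$$\sum_{k\ge1}b_k^2\,\xi_k\otimes\xi_k,\qquad b_k\in C_0^\infty(\Omega\times(0,\infty)),\quad|\xi_k|=1,$$
which is locally finite in $t$. We keep the notation $\bar u,\bar\sigma,R$ for these approximations. They still satisfy \eqref{a5} and \eqref{a6}.

\emph{Step 3: removal of $R$.} We add to $\bar u$, one after another, the fields
\begin{align*}
w_k&=\Divo\big(\kappa^{-1}b_k\Theta(\kappa\,\nu_k\cdot x)(\xi_k\otimes\nu_k-\nu_k\otimes\xi_k)\big)\\
&=b_k\Theta'(\kappa\,\nu_k\cdot x)\xi_k+O(\kappa^{-1}).
\end{align*}
Here $\nu_k\perp\xi_k$ is a unit vector, and $\Theta$ is smooth and $1$-periodic with $\int_0^1\Theta'^2=1$. First choose $\Theta$ with $\int_0^1|\Theta'|$ small, and then $\kappa$ large; both depend on $k$. In this way $w_k$, $\partial_tw_k$ and the product of $w_k$ with the current velocity become as small in $L_1$ as we wish, and so does the number $\|w_k\|^2-\|b_k\|^2$. Moreover,
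$$\Divo(w_k\otimes w_k-b_k^2\,\xi_k\otimes\xi_k)=(\Theta'^2-1)(\xi_k\cdot\nabla b_k^2)\xi_k+\Divo O(\kappa^{-1})$$
tends to zero in $X$, uniformly in $t$, by Lemma \ref{lx}. We keep all these errors below $2^{-k}\eps(t)$.

The pair $(\bar u+\sum w_k,\bar\sigma)$ is regular. As $t\to0$, its velocity tends to $a$ in $L_1$ and its $L_2$-norm tends to $\|a\|$, so it converges in $L_2$. By \eqref{a5} and \eqref{a6}, this pair has $\|f\|_*\le C\eps$ and $\Gamma\ge c\,\omega-C\eps$. For small $\eps_0$ it is a subsolution.
\end{proof}

\begin{lemma}\label{ex2}
If $a\in V$ and $\sigma_0\ne0$, there is a subsolution with
\begin{equation}\label{int}
\int_0^1\big(\|m\nabla u\|_{L_1}+\|mg\|_{L_1}+M^2\big)\,dt<\infty .
\end{equation}
\end{lemma}

\begin{proof}
We first work near $t=0$. Take $s_k\in C_0^\infty(\Omega,\R^{n\times n}_0)$ with $\|s_k-\sigma_0\|\le2^{-k}$. Interpolate them linearly between moments $t_k$ which decrease to zero so fast that the interpolant satisfies $\|s(t)\|_{C^1}\le t^{-1/4}$. Note that $\int_0\|s'\|\,dt<\infty$. Similarly, Lemma \ref{lx} provides piecewise constant functions $h,h^*$ with values in $\cV$ such that $\|h\|_{H^1},\|h^*\|_{H^1}\le t^{-1/2}$ and
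$$h(t)\to\Divo(\sigma_0-a\otimes a),\qquad h^*(t)\to\Divo\sigma_0\qquad\text{in }X\text{ as }t\to0 .$$
Let $\theta(t)\in(0,1)$ be smooth and increasing, with $\theta(+0)=0$. Put
$$\sigma=(1-\theta)s,\qquad v(t)=a+\int_0^t(h-\theta h^*).$$
Let $u$ be a piecewise linear function with values in $\cV$ such that $\|u-v\|_{H^1}+\|\partial_t(u-v)\|\le t$. Then $\|u-a\|_{H^1}\le C\sqrt t$, and
\begin{multline*}
f=\big(h-\Divo(\sigma_0-a\otimes a)\big)-\theta\big(h^*-\Divo\sigma_0\big)\\
+\Divo\big(u\otimes u-a\otimes a-(1-\theta)(s-\sigma_0)\big)+\partial_t(u-v).
\end{multline*}
Hence there is a function $\varpi(t)\to0$, independent of $\theta$, for which
$$\|f\|_*\le\varpi,\qquad\Gamma\ge\frac{\theta\|\sigma_0\|^2}{2\mu}-\varpi .$$
Choose $\theta$ so that $\varpi/\theta\to0$ as $t\to0$. Then $\Gamma>4C_*\|f\|_*$ on some interval $(0,2T)$. The integrand in \eqref{int} is bounded by a constant times $\theta'+\|s'\|+t^{-1/2}$, so it is integrable near zero.

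It remains to continue this pair. We may assume that $T$ is not a point of the partition. Lemma \ref{ex1}, with the initial moment $T$ and the nonzero data $(u,\sigma)(T)$, gives a subsolution $(u_2,\sigma_2)$ on $(T,\infty)$. Its gap $\Gamma_2$, and thus $\|f_2\|_*$, tend to zero as $t\to T$. We pass from the first pair to the second one by a convex combination whose coefficient is linear in $t\in[T+\tau,T+2\tau]$. As $\tau\to0$, on this interval both pairs tend to $(u,\sigma)(T)$ in $L_2$, and
$$\|u-u_2\|_*\le2\tau\big(\|f(T)\|_*+o(1)\big).$$
So the glued pair has there a residual of norm at most $3\|f(T)\|_*+o(1)$ and the gap $\Gamma(T)+o(1)$. Afterwards its gap is $\Gamma(T)+\Gamma_2+o(1)$. For small $\tau$ it is a subsolution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mai}]
For zero data we take the zero solution. Otherwise, let $(u,\sigma)$ be the subsolution from Lemma \ref{ex1} or, in case b), from Lemma \ref{ex2}. Fix $\zeta\in C_0^\infty(\Omega\times(0,\infty),\R^{n\times n}_0)$ with $\|\zeta(1)\|=1$. By \eqref{sub}, the pair $(u,\sigma+2^{-j}\zeta)$ is a subsolution for all large $j$. Proposition \ref{lim} with $\eps=2^{-j}/10$ turns it into a weak solution satisfying \eqref{en}. The stresses of these solutions at $t=1$ are pairwise distinct, and a) is proved. In case b), we sum \eqref{cost} over the dyadic intervals that meet $(0,T)$ and use \eqref{int}.
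\end{proof}

\begin{remark}
The argument relies on \eqref{key}, that is, on the boundedness of the stress under an unbounded simple shear. For the upper-convected Maxwell fluid the stress in a band would grow quadratically with the shear, and the proof of Lemma \ref{slip} breaks down.
\end{remark}

\begin{remark}
Several questions remain open. We do not know whether $\nabla u$ can be made integrable up to $t=0$ for all data, whether it can be made square integrable, or whether the energy balance can be made local. We also do not claim that our solutions are limits of solutions of the Maxwell-$\alpha$ equations, so the relevance of the ``ultra-generalized'' solutions proposed in \cite{vor} is still undecided. Theorem \ref{mai} shows that a criterion selecting the physical solution must use more than the total energy.
\end{remark}

\section{Appendix. The travelling dipole}

\begin{lemma}\label{ldip}
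For every unit vector $\xi\in\R^n$, $n=2,3$, and every $\delta>0$ there is a smooth divergence-free field $U$ on $\R^n$ with the following properties.

a) $\|U\|_{L_2(\R^n)}+\|\nabla U\|_{L_1(\R^n)}\le C(n)$. For $|x|\geq2$, $U$ coincides with a field $U_\infty$ which is homogeneous of degree $-n$ and is the divergence of a skew matrix field smooth outside the origin.

b) $-\xi\cdot\nabla U+\Divo(U\otimes U)=\nabla P+\Divo Q$ with a symmetric $Q$ such that $\|Q\|_{L_1(\R^n)}\le\delta$.

c) $U$ is the sum of a gradient and of a bounded, compactly supported field whose integral is $2\pi\xi$.
\end{lemma}

\begin{proof}
We start from the Lamb--Chaplygin dipole ($n=2$) and Hill's vortex ($n=3$), see \cite[Art.~165]{lamb}. These are Lipschitz travelling waves $U^0(x-t\xi)$ of the Euler equations. Outside the unit ball $B$,
$$U^0=U_\infty=\nabla\Pi,\qquad\Pi=-\frac{\xi\cdot x}{(n-1)|x|^n}.$$
Inside $B$, for $n=3$,
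$$U^0=\xi+\tfrac32\big((1-2|x|^2)\xi+(\xi\cdot x)x\big).$$
For $n=2$ and $\xi=(1,0)$ we have in $B$
$$U^0=\xi+(\partial_2\psi,-\partial_1\psi),\qquad\psi=-\frac{2J_1(k|x|)}{kJ_1'(k)}\,\frac{x_2}{|x|},$$
where $k$ is the first positive zero of the Bessel function $J_1$.

The field $U_\infty$ is a multiple of $\Divo(\nabla N\otimes\xi-\xi\otimes\nabla N)$, so $U^0$ satisfies a). It satisfies b) with $Q=0$. Extend $\Pi$ smoothly into $B$. Since $U^0\cdot x=\xi\cdot x$ on $\partial B$,
$$\int_{\R^n}(U^0-\nabla\Pi)=\int_{\partial B}x\,(\xi\cdot x)-\int_{\partial B}\Pi\,x=\frac n{n-1}|B|\,\xi=2\pi\xi,$$
which is c).

Now let $U$ be the convolution of $U^0$ with a radial mollifier of small radius. This preserves c), and also a), because $U_\infty$ is harmonic. In b), the tensor $Q$ is the difference between $U\otimes U$ and the mollification of $U^0\otimes U^0$. It tends to zero in $L_1$ together with the radius.
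\end{proof}

\end{document}
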